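\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\done}{\hfill$\blacksquare$\medskip}

\begin{document}

\title{Soliton resolution for the energy-critical, defocusing wave equation with a potential in the nonradial case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every finite energy solution of the energy-critical defocusing wave equation with a short range potential in $\R\times\R^d$, $d=3,4,5$, approaches the set of steady states once a free wave is subtracted. No symmetry, sign or smallness condition is imposed on the data or on the potential.
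\end{abstract}

\section{Introduction}

This paper is concerned with the Cauchy problem
\begin{equation}\label{equ}
\left\{\begin{aligned}
&u_{tt}-\Delta u-Vu+f(u)=0\quad\text{in }\R\times\R^d,\quad d=3,4,5,\\
&(u,u_t)|_{t=0}=(u_0,u_1)\in\HH:=\dot H^1(\R^d)\times L^2(\R^d),
\end{aligned}\right.
\end{equation}
where $u$ is real-valued, $f(u)=|u|^{p-1}u$ and $p=\frac{d+2}{d-2}$. The potential $V$ is real, measurable and satisfies
\begin{equation}\label{pot}
|V(x)|\le C\langle x\rangle^{-2-\delta}
\end{equation}
for some $\delta>0$, which we may take to be at most $\frac12$. The power $p$ is critical for the conserved energy
\[
E(u)=\int\Big(\frac12u_t^2+\frac12|\nabla u|^2-\frac12Vu^2+\frac1{p+1}|u|^{p+1}\Big)dx .
\]

All solutions of (\ref{equ}) are global. When $V=0$ they all scatter \cite{SS,BS,BG,Na}. A potential can create nonzero steady states, that is, nonzero elements of
\[
\Sigma=\big\{\varphi\in\dot H^1:\ -\Delta\varphi-V\varphi+f(\varphi)=0\big\},
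\]
and a deep potential creates many of them, including unstable ones. The soliton resolution conjecture for (\ref{equ}) asserts that steady states and free waves account for the long time behavior of every solution.

For $d=3$, radial $V$ and radial data, this was proved by Jia, Liu and Xu \cite{JLX}, using the channel of energy inequalities of Duyckaerts, Kenig and Merle \cite{DKM13}. Jia, Liu, Schlag and Xu then described the set of solutions which scatter to a given unstable steady state, first in the radial case \cite{JLSX1} and later without symmetry \cite{JLSX2}. To our knowledge, the resolution of an arbitrary nonradial solution has remained open. One obstruction is that the exterior channel inequality has an infinite dimensional space of exceptional data in the nonradial case \cite{CL}. Another is that $V$ destroys the sign of the Morawetz and virial identities, on which nonradial results such as \cite{DJKM} rely.

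Our main result settles the problem.

\begin{theorem}\label{main}
Let $d\in\{3,4,5\}$, let $V$ satisfy $(\ref{pot})$, and let $u$ be any solution of $(\ref{equ})$. There is a finite energy solution $u_+$ of the free wave equation such that
\[
\lim_{t\to+\infty}\ \inf_{\varphi\in\Sigma}\big\|(u,\partial_tu)(t)-(u_+,\partial_tu_+)(t)-(\varphi,0)\big\|_{\HH}=0 .
\]
More precisely, the forward orbit of $(u-u_+,\partial_t(u-u_+))$ is precompact in $\HH$. Its limit points as $t\to+\infty$ form a compact connected subset of $\Sigma\times\{0\}$, on which the energy equals $E(u)$ minus the free energy of $u_+$. The same holds as $t\to-\infty$.
\end{theorem}

\begin{corollary}\label{cor}
Let $u$ and $u_+$ be as in Theorem \ref{main}.
\begin{enumerate}
\item[$(1)$] If $\Sigma$ is at most countable, then $(u-u_+,\partial_t(u-u_+))(t)\to(\varphi,0)$ in $\HH$ for a single $\varphi\in\Sigma$.
\item[$(2)$] If $-\Delta-V\ge0$, then $u$ scatters to $u_+$ in $\HH$.
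\end{enumerate}
\end{corollary}

For $d=3$ the set $\Sigma$ is finite for generic $V$, see \cite{JLX,JLSX2}. When $\Sigma$ contains a continuum we do not claim convergence to a single state. Part (2) needs no repulsivity condition on $V$.

We follow the two step scheme that Miao, Xu and Zhao \cite{MXZ}, after Kenig and Merle \cite{KM}, used for the energy-critical Hartree equation. One first extracts a solution with precompact orbit, and then classifies such solutions by a truncated virial identity. In \cite{MXZ}, as in the recent nonradial works \cite{CN,SZ}, the coercivity comes from a variational estimate below the ground state. No such estimate is available here, and we apply the virial identity to two other objects.

The first is the energy lost in a weak limit. It does not feel the potential, so its virial has a sign, and this gives compactness. The second is the difference $U(t+h)-U(t)$, where $U$ has a precompact orbit. A hierarchy of virial identities with growing weights shows that this difference decays faster than any power of $|x|$. The only obstructions are the static multipoles, and they are absent because the difference has time average zero. A Carleman inequality then shows that it vanishes.

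Several ingredients have antecedents. The multipliers are of Morawetz type \cite{Mo}; see also \cite{BS,Sh}. Lemma \ref{good} is close to the channel of energy for outgoing data in \cite{DJKM}. Compactness modulo radiation was proved by Tao \cite{Tao} for a radial Schr\"odinger analogue in high dimensions, and the extra regularity of compact orbits is a theme of \cite{HR}. Proving rapid decay first and vanishing second is the classical way of excluding embedded eigenvalues \cite{Ka,FH}. Power weights whose exponent avoids the spectrum of the sphere are standard in elliptic unique continuation \cite{ABG}. For wave equations, see \cite{ASS,AS} on unique continuation from infinity and \cite{PS} on periodic solutions.

We now fix some notation. We write $A\lesssim B$ if $A\le CB$. The constant may depend on $d$, on $V$ and on the solution under study, but not on times, radii or the parameter $h$. We set
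\[
\Box=\partial_t^2-\Delta,\qquad \vec w=(w,w_t),\qquad \partial w=(w_t,\nabla w),\qquad x=r\omega,\quad r=|x| .
\]
With $\alpha=\frac{d-1}2$ and $\nabla_\perp=r^{-1}\nabla_\omega$, let
\[
Dw=w_r+\frac\alpha rw,\qquad \Gamma(w)=|\nabla_\perp w|^2+\alpha(\alpha-1)\frac{w^2}{r^2},\qquad
e(w)=\frac12|\partial w|^2+\frac{\mu}{p+1}|w|^{p+1}.
\]
Here $\mu=1$, except that we take $\mu=0$ when dealing with a linear equation. For an interval $I$, put
\[
X(I)=L^p(I;L^{2p}),\qquad Y(I)=L^{p'}(I;L^{2p'}),
\]
so that $\|Wv\|_{L^1L^2}\le\|W\|_Y\|v\|_X$ and $\||w|^{p-1}\|_Y=\|w\|_X^{p-1}$. A solution always satisfies $\vec w\in C(I;\HH)$ and lies in $X$ on compact subintervals.

Three smooth cutoffs with values in $[0,1]$ are fixed throughout. The function $\chi$ vanishes on $[0,\frac12]$ and equals $1$ on $[1,\infty)$. The function $\theta$ is supported in $[-2,2]$ and equals $1$ on $[-1,1]$. The function $\zeta$ is supported in $[\frac14,3]$ and equals $1$ on $[\frac12,2]$.

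Section 2 collects known facts and constructs $u_+$. Section 3 contains the virial estimates. Compactness is proved in Section 4, and rigidity, together with Theorem \ref{main}, in Section 5.

\section{Review of the Cauchy problem}

We often use the exterior Hardy and Sobolev inequalities
\begin{equation}\label{hardy}
\|w/r\|_{L^2(r>R)}+\|w\|_{L^{p+1}(r>R)}\lesssim\|\nabla w\|_{L^2(r>R)},\qquad w\in\dot H^1,\quad R\ge0 .
\end{equation}
The next lemma is the Strichartz estimate \cite{GV}, iterated over subintervals on which $\|W\|_Y$ is small.

\begin{lemma}[Strichartz estimate]\label{str}
Let $t_0\in I$, $W\in Y(I)$ and $F\in L^1(I;L^2)$. For any data $\vec v(t_0)\in\HH$, the equation $\Box v=Wv+F$ has a unique solution, and
\[
\|\vec v\|_{L^\infty(I;\HH)}+\|v\|_{X(I)}\le C(\|W\|_{Y(I)})\big(\|\vec v(t_0)\|_\HH+\|F\|_{L^1(I;L^2)}\big).
\]
If the data vanish for $r>R$ and $F$ vanishes for $r>R+|t-t_0|$, then $v$ vanishes for $r>R+|t-t_0|$.
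\end{lemma}

\begin{proposition}[The forced equation]\label{forced}
Let $t_0\in I$ and $\|\vec w(t_0)\|_\HH+\|F\|_{L^1(I;L^2)}\le A$. Then $\Box w+f(w)=F$ has a unique solution on $I$, and
\[
\|\vec w\|_{L^\infty(I;\HH)}+\|w\|_{X(I)}\le C(A).
\]
In these norms the solution is a Lipschitz function of $(\vec w(t_0),F)$, with constant $C(A)$. Its values in $\{r>R+|t-t_0|\}$ depend only on the data and the source in that set.
\end{proposition}

{\bf Proof: } For $F=0$, existence and the uniform bound are known \cite{SS,BG,Na}; see also \cite{Po} for $d=4,5$. In general, the inequality $|\frac d{dt}\int e(w)|\le\|F\|_{L^2}\|w_t\|_{L^2}$ bounds $\vec w$ in $\HH$.

Divide $I$ into $O(1+A/\eta)$ intervals on which $\|F\|_{L^1L^2}\le\eta$. On each of them, compare $w$ with the unforced solution that has the same data. As long as the difference has $X$ norm at most $1$, it solves a linear equation with $\|W\|_Y\le C(A)$, so Lemma \ref{str} bounds it by $C(A)\eta$. For small $\eta$, a continuity argument gives the bound for $w$. The remaining claims follow from Lemma \ref{str}, applied to the difference of two solutions.\done

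\begin{remark}\label{global}
Since $V\in L^{d/2}$, we have $E(u)\ge\frac12\|\vec u\|_\HH^2-C$. Also $\|Vu\|_{L^2}\lesssim\|\nabla u\|_{L^2}$. Proposition \ref{forced} with $F=Vu$ therefore shows that every solution of $(\ref{equ})$ is global and that
\[
\sup_{t\in\R}\big(\|\vec u(t)\|_\HH+\|u\|_{X([t,t+1])}\big)<\infty .
\]
By Lemma \ref{str}, the map $\vec u(0)\mapsto u$ is continuous from $\HH$ to $X([0,1])$.
\end{remark}

\begin{lemma}[Radiation field {\cite{Fr}, \cite[Theorem 2.1]{DKM19}}]\label{field}
Let $v$ be a free wave of finite energy. There is a unique $G\in L^2(\R\times S^{d-1})$ such that, as $t\to+\infty$,
\[
r^\alpha v_t-G(r-t,\omega)\to0,\qquad r^\alpha v_r+G(r-t,\omega)\to0\qquad\text{in }L^2(dr\,d\omega),
\]
and $\|\nabla_\perp v\|_{L^2}+\|v/r\|_{L^2}+\|v\|_{L^{p+1}}\to0$. The map $\vec v(0)\mapsto G$ is a linear bijection from $\HH$ onto $L^2(\R\times S^{d-1})$, and $\frac12\|\vec v(0)\|^2_\HH=\|G\|_{L^2}^2$.
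\end{lemma}

\begin{proposition}[Extraction of the free wave]\label{rad}
For every solution $u$ of $(\ref{equ})$ there is a free wave $u_+$ of finite energy such that
\begin{equation}\label{rad1}
\lim_{t\to+\infty}\int_{r>t-A}|\partial(u-u_+)|^2dx=0\qquad\text{for all }A\in\R .
\end{equation}
\end{proposition}

{\bf Proof: } For $\tau\ge0$, let $u^\tau$ solve $\Box u^\tau+f(u^\tau)=\one_{\{r>t-\tau\}}Vu$ on $[\tau,\infty)$ with data $\vec u(\tau)$. The $L^2$ norm of the source is $O(\langle t-\tau\rangle^{-1-\delta})$. By Proposition \ref{forced}, $u^\tau=u$ for $r>t-\tau$, and $\Box u^\tau$ is bounded in $L^1L^2$ uniformly in $\tau$.

Hence $u^\tau$ scatters to a free wave whose radiation field $G^\tau(s,\omega)$ is bounded in $L^2$ uniformly in $\tau$. If $\tau<\tau'$, then $G^\tau=G^{\tau'}$ for $s>-\tau$. So there is $G\in L^2$ which equals $G^\tau$ on $\{s>-\tau\}$ for each $\tau$. We take for $u_+$ the free wave with radiation field $G$.\done

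We write $E_+=\frac12\|\vec u_+(0)\|_\HH^2$. From (\ref{hardy}), (\ref{rad1}) and Lemma \ref{field} we get
\begin{equation}\label{rad2}
\lim_{t\to+\infty}\int_{r>t-A}e(u(t))\,dx=\int_{s>-A}G^2\,ds\,d\omega\ \nearrow\ E_+\qquad\text{as }A\to+\infty ,
\end{equation}
and, since the energy of $u_+$ concentrates near $r=t$,
\begin{equation}\label{rad3}
\vec u_+(t)\rightharpoonup0,\qquad \langle\vec u(t),\vec u_+(t)\rangle_\HH\to2E_+\qquad\text{as }t\to+\infty .
\end{equation}

\section{Some virial estimates}

In this section $w$ solves $\Box w+\mu f(w)=F$, where $\mu\in\{0,1\}$ and $F\in L^1_{loc}L^2$.

\begin{lemma}[Local virial identity]\label{virial}
Let $\phi(t,r)$ be bounded and Lipschitz, with $\phi(t,0)=0$, and set $M(t)=-\int\phi\,w_t\,Dw\,dx$. Then
\begin{equation}\label{vir}
\begin{aligned}
M'+\int\phi F\,Dw\,dx=\int\Big[&\frac{\phi_r}2\big(w_t^2+(Dw)^2\big)-\phi_tw_tDw+\Big(\frac\phi r-\frac{\phi_r}2\Big)\Gamma(w)\\
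&+\mu\Big(\frac{d-1}{d}\,\frac\phi r-\frac{d-2}{2d}\,\phi_r\Big)|w|^{p+1}\Big]dx .
\end{aligned}
\end{equation}
\end{lemma}

{\bf Proof: } The function $\psi=r^\alpha w$ satisfies $\psi_r=r^\alpha Dw$ and
\begin{equation}\label{psi}
\psi_{tt}-\psi_{rr}+r^{-2}\big(-\Delta_\omega+\alpha(\alpha-1)\big)\psi=r^\alpha\Box w .
\end{equation}
For smooth $w$ with compact spatial support and $\mu=0$, multiply by $\phi\psi_r$ and integrate by parts in $dr\,d\omega$. After integration in time, every term is continuous with respect to $\vec w\in C_t\HH$ and $\Box w\in L^1L^2$. So the identity holds for $\mu=0$ by density. For $\mu=1$, apply it with the source $F-f(w)$ and integrate by parts in $\int\phi f(w)Dw\,dx$.\done

It is convenient to introduce the modified energy density
\[
\tilde e(w)=\frac12\big(w_t^2+(Dw)^2+\Gamma(w)\big)+\frac\mu{p+1}|w|^{p+1}.
\]
Where $\phi=r$, the integrand on the right of (\ref{vir}) is $\tilde e(w)+\frac\mu d|w|^{p+1}$. Moreover $r^{d-1}(\tilde e-e)=\frac\alpha2\partial_r(r^{d-2}w^2)$, so
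\begin{equation}\label{tilde}
\int\tilde e\,dx=\int e\,dx,\qquad \int_{r>R}\tilde e\,dx=\int_{r>R}e\,dx-\frac\alpha{2R}\int_{r=R}w^2dS .
\end{equation}

Our main weight is
\begin{equation}\label{weight}
\phi(t,r)=\min\Big\{1,\frac r{\rho(t)}\Big\}^{3/2},\qquad \rho>0,\quad|\rho'|\le1 .
\end{equation}
For $r<\rho$ we have $\phi_r=\frac32\phi/r$ and $\phi_t=-\frac32\rho'\phi/\rho$. Hence the integrand on the right of (\ref{vir}) is nonnegative everywhere, and
\begin{equation}\label{pos}
M'+\int\phi F\,Dw\,dx\ge\frac14\int_{r<\rho}\frac\phi r\Big[w_t^2+(Dw)^2+\frac{2r\rho'}\rho w_tDw+\Gamma(w)+\mu|w|^{p+1}\Big]dx .
\end{equation}
This uses that the exponent in (\ref{weight}) is less than $2$. Because the exponent is at least $1+\delta$, (\ref{pot}) and Hardy's inequality also give
\begin{equation}\label{poterr}
\|\phi Vw\|_{L^2}\lesssim\rho^{-1-\delta}\|\nabla w\|_{L^2}.
\end{equation}

\begin{lemma}[Bound on the exterior energy]\label{ext}
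Let $t_1<t_0<t_2$ and $L>0$. Let $\phi$ be given by $(\ref{weight})$ with
\begin{equation}\label{rho}
\rho(t)=L+\tfrac12|t-t_0| .
\end{equation}
Then, with norms taken over $[t_1,t_2]$,
\[
\int_{r>L}e(w(t_0))\,dx\le\int_{r>\rho(t_2)/2}e(w(t_2))\,dx+C|M(t_2)-M(t_1)|+C\|\vec w\|_{L^\infty\HH}\|\phi F\|_{L^1L^2}.
\]
\end{lemma}

{\bf Proof: } For $\psi=r^\alpha w$, an integration by parts gives $\int_0^\rho r^{-3/2}\psi^2dr\le16\int_0^\rho r^{1/2}\psi_r^2dr$. Since $|\rho'|\le\frac12$, this and (\ref{pos}) yield
\[
\frac1\rho\int_{\rho/2<r<\rho}e(w)\,dx\lesssim M'+\int\phi F\,Dw\,dx .
\]
On the other hand, $\partial_te=\mathrm{div}(w_t\nabla w)+Fw_t$ and $\chi(r/\rho)\lesssim\phi$. Therefore
\[
\Big|\frac d{dt}\int\chi(r/\rho)\,e(w)\,dx\Big|\lesssim\frac1\rho\int_{\rho/2<r<\rho}e(w)\,dx+\int\phi|Fw_t|\,dx .
\]
Integrate the first inequality over $[t_1,t_2]$ and the second over $[t_0,t_2]$.\done

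\section{Existence and compactness of a limiting element}

Fix a solution $u$ of (\ref{equ}), and let $u_+$ be given by Proposition \ref{rad}. Apply (\ref{pos}) to $u$ with $F=Vu$ and $\rho(t)=t$. The function $M$ is bounded, and the source term is integrable on $[1,\infty)$ by (\ref{poterr}). Hence
\begin{equation}\label{Jint}
\int_1^\infty J(t)\,\frac{dt}t<\infty,
\end{equation}
where
\[
J(t)=\int_{r<t}\Big(\frac rt\Big)^{1/2}\Big[\Big(1-\frac rt\Big)\big(u_t^2+(Du)^2\big)+\frac rt(u_t+Du)^2+\Gamma(u)+|u|^{p+1}\Big]dx .
\]
We first describe the solution at times when $J$ is small.

\begin{lemma}\label{good}
Let $T\to+\infty$ along a sequence on which $J(T)\to0$. Then, for every $\epsilon\in(0,\frac12)$, the following hold at time $T$:
\begin{gather}
\int_{r>\epsilon T}\Big((u_t+u_r)^2+|\nabla_\perp u|^2+\frac{u^2}{r^2}+|u|^{p+1}\Big)dx\to0,\label{g1}\\
\int_{r>\epsilon T,\ |r-T|>\epsilon T}e(u)\,dx\to0,\label{g2}\\
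\int_{r>\epsilon T}e(u)\,dx\to E_+ .\label{g3}
\end{gather}
\end{lemma}

{\bf Proof: } In the region $\epsilon T<r<T$, (\ref{g1}) and (\ref{g2}) follow from $J(T)\to0$; the term $u^2/r^2$ is controlled by $|u|^{p+1}$ through H\"older's inequality. In the region $r>T$ they follow from (\ref{rad1}), (\ref{hardy}) and Lemma \ref{field}. The lower bound in (\ref{g3}) follows from (\ref{rad2}).

For the upper bound, let $z$ solve $\Box z+f(z)=0$ with $\vec z(T)=\zeta(r/T)\vec u(T)$. Below, all terms $o(\cdot)$ are uniform in $t\ge T$. By (\ref{g1}) and (\ref{g2}), the conserved energy of $z$ is
\begin{equation}\label{Ez}
E_z:=\int e(z)\,dx=\int_{r>\epsilon T}e(u(T))\,dx+o(1).
\end{equation}

We claim that this energy stays near the cone $r=t$. Since $z(t)$ is supported in $r\le t+2T$, we may use Lemma \ref{virial} with $\phi=r$. Together with (\ref{tilde}), it shows that
\[
Q(t)=\int\big(t\,\tilde e(z)+r\,z_tDz\big)dx\qquad\text{satisfies}\qquad Q'=-\frac1d\int|z|^{p+1}dx\le0 .
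\]
At time $T$, (\ref{g1}) and (\ref{g2}), with $\epsilon$ arbitrarily small, give
\[
\frac{Q(T)}T=\int\Big[\frac12(z_t+Dz)^2+\frac12\Gamma(z)+\frac{|z|^{p+1}}{p+1}+\Big(\frac rT-1\Big)z_tDz\Big]dx=o(1).
\]
As $|z_tDz|\le\tilde e(z)$, we obtain $\int(t-r)\,\tilde e(z(t))\,dx\le o(T)$.

The energy of $z$ outside a forward light cone does not increase. So (\ref{tilde}), (\ref{g1}) and (\ref{g2}) give
\[
\int_{r>t}(r-t)\,\tilde e(z(t))\,dx=\int_0^{2T}\!\!\int_{r>t+s}\tilde e(z(t))\,dx\,ds\le\int_0^{2T}\!\!\int_{r>T+s}e(z(T))\,dx\,ds=o(T).
\]
Adding the last two bounds, we find $\int_{r<t-T/2}\tilde e(z(t))\,dx=o(1)$. By (\ref{tilde}) this proves the claim, in the form
\begin{equation}\label{chan}
\int_{r>t-T/2}e(z(t))\,dx\ge E_z-o(1).
\end{equation}

It remains to compare $z$ with $u$. Let $\zeta_1$ equal $\zeta$ on $[0,1]$ and $1$ on $[1,\infty)$. For $t\ge T$ let $y$ solve
\[
\Box y+f(y)=\one_{\{r>t-T/2\}}Vu,\qquad \vec y(T)=\zeta_1(r/T)\vec u(T).
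\]
Then $y=u$ for $r>t-T/2$. The source is $O(T^{-\delta})$ in $L^1L^2$, and $\|\vec y(T)-\vec z(T)\|_\HH=o(1)$ by (\ref{g2}) and (\ref{hardy}). Proposition \ref{forced} gives $\|\vec y(t)-\vec z(t)\|_\HH=o(1)$.

Thus (\ref{chan}) holds with $u$ in place of $z$ on the left. Letting $t\to+\infty$ for fixed $T$ and using (\ref{rad2}), we get $E_z\le E_++o(1)$. In view of (\ref{Ez}), this proves (\ref{g3}).\done

We can now pass from these special times to all times, and from the radius $\epsilon t$ to a fixed radius.

\begin{proposition}[Localization of the energy]\label{tight}
For all $L\ge1$,
\begin{equation}\label{t1}
\limsup_{t\to+\infty}\int_{r>L}e(u(t))\,dx\le E_++CL^{-\delta},\qquad
\limsup_{t\to+\infty}\int_{L<r<2L}e(u(t))\,dx\le CL^{-\delta}.
\end{equation}
\end{proposition}

{\bf Proof: } Let $t_0\to+\infty$ along any sequence. By (\ref{Jint}) we can choose $t_1\in[\frac23t_0,\frac34t_0]$ and $t_2\in[\frac54t_0,\frac32t_0]$ with $J(t_1)+J(t_2)\to0$. Take $\rho$ as in (\ref{rho}). For large $t_0$ we have $t_j/12\le\rho(t_j)\le t_j/2$, $j=1,2$.

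We claim that $M(t_j)\to E_+$. The region $r<\epsilon t_j$ contributes $O(\epsilon^{3/2})$. The region $\epsilon t_j<r<t_j/2$ contributes $o(1)$ by (\ref{g2}). For $r>t_j/2$ we have $\phi=1$ and
\[
-u_tDu=\tfrac12\big(u_t^2+(Du)^2\big)-\tfrac12(u_t+Du)^2,
\]
so this region contributes $E_++o(1)$ by Lemma \ref{good}. The claim follows.

Now apply Lemma \ref{ext} with $F=Vu$. The first term on its right side tends to $E_+$, and the second tends to $0$. By (\ref{poterr}), the third is $\lesssim\int_\R\rho^{-1-\delta}dt\lesssim L^{-\delta}$. This proves the first bound in (\ref{t1}). The second follows from it, because $\liminf_{t\to+\infty}\int_{r>2L}e(u(t))\,dx\ge E_+$ by (\ref{rad2}).\done

\begin{proposition}[Precompactness of the flow modulo the free wave]\label{compact}
Every sequence $t_n\to+\infty$ has a subsequence for which there is a solution $U$ of $(\ref{equ})$ with $E(U)=E(u)-E_+$ and
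\[
\vec u(t_n+t)-\vec u_+(t_n+t)\to\vec U(t)\quad\text{in }\HH,\qquad\text{for all }t\in\R .
\]
Consequently $K=\{\vec u(t)-\vec u_+(t):t\ge0\}$ is precompact in $\HH$, and $\vec U(t)\in\overline K$ for all $t\in\R$.
\end{proposition}

{\bf Proof: } Let $u_n=u(t_n+\cdot)$. By Remark \ref{global} and the Arzel\`a--Ascoli theorem, after extraction there is $U$ such that $\vec u_n(t)\rightharpoonup\vec U(t)$ in $\HH$ and $u_n(t)\to U(t)$ in $L^q_{loc}$ for all $t$ and all $q<p+1$. The function $U$ satisfies the equation in the sense of distributions and lies in $X$ on compact intervals. Hence $\Box U\in L^1_{loc}L^2$, and $U$ is a solution.

Define the loss of energy
\[
\kappa=E(u)-E_+-E(U).
\]
Since $V\in L^{d/2}$, the form $\int Vw^2dx$ is weakly continuous on $\dot H^1$. Conservation of energy then gives, for every $t$,
\begin{equation}\label{defect}
\lim_{n\to\infty}\int e(u_n(t))\,dx=\kappa+E_++\int e(U(t))\,dx .
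\end{equation}

We show that $\kappa\le0$. By (\ref{defect}) and (\ref{t1}),
\begin{equation}\label{defect2}
\liminf_{n\to\infty}\int_{r<L}\big(e(u_n(t))-e(U(t))\big)dx\ge\kappa-CL^{-\delta}.
\end{equation}
Let $M_n$ and $M_U$ be the virials of $u_n$ and $U$ for the weight $\phi=r\,\theta(r/L)$. Both are $O(L)$. We compare the terms of (\ref{vir}) at a fixed time.

The source term $\int\phi Vu_nDu_n\,dx$ converges to $\int\phi VU\,DU\,dx$, because $u_n\to U$ in $L^2_{loc}$ and $Du_n\rightharpoonup DU$ in $L^2$. For $r<L$ the integrand is $\tilde e+\frac1d|\cdot|^{p+1}$. The trace term in (\ref{tilde}) is weakly continuous and the $L^{p+1}$ norm is weakly lower semicontinuous, so (\ref{defect2}) also holds for this integrand. For $L<r<2L$ the integrand is $O(e(w)+L^{-2}w^2)$. By (\ref{t1}) and H\"older's inequality, its integral is bounded in the limit $n\to\infty$ by a quantity that tends to $0$ as $L\to\infty$ and does not depend on $t$. By lower semicontinuity the same is true for $U$.

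Hence $\liminf_n(M_n'-M_U')(t)\ge\kappa-\eta(L)$, where $\eta(L)\to0$ as $L\to\infty$. For fixed $L$ these derivatives are uniformly bounded, so Fatou's lemma gives
\[
T\big(\kappa-\eta(L)\big)\le CL\qquad\text{for all }T>0 .
\]
Letting $T\to\infty$ and then $L\to\infty$, we obtain $\kappa\le0$.

Finally, (\ref{rad3}) and the weak convergence give
\[
\tfrac12\|\vec u_n(t)-\vec u_+(t_n+t)-\vec U(t)\|^2_\HH=\tfrac12\|\vec u_n(t)\|_\HH^2-E_+-\tfrac12\|\vec U(t)\|_\HH^2+o(1).
\]
By (\ref{defect}) and lower semicontinuity of the $L^{p+1}$ norm, the right side is at most $\kappa+o(1)$. So $\kappa=0$ and the convergence is strong.\done

\section{Rigidity theorem}

It remains to identify the limiting element.

\begin{theorem}\label{rigid}
Let $U$ be a solution of $(\ref{equ})$ such that $\{\vec U(t):t\in\R\}$ is precompact in $\HH$. Then $U$ does not depend on $t$.
\end{theorem}

For $0<h\le1$ put $v_h(t)=U(t+h)-U(t)$. The orbit of $\vec v_h$ is precompact, and
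\begin{equation}\label{lin}
\Box v_h=W_hv_h,\qquad |W_h|\le|V|+p\,|U(t+h)|^{p-1}+p\,|U(t)|^{p-1}.
\end{equation}
Moreover $\int_0^Tv_h\,dt=\int_T^{T+h}U\,dt-\int_0^hU\,dt$. So $v=v_h$ satisfies
\begin{equation}\label{mean}
\frac1T\int_0^Tv(t)\,dt\to0\quad\text{in }\dot H^1\quad\text{as }T\to\infty .
\end{equation}

Let $A_1=\{r<2\}$ and $A_R=\{R\le r<2R\}$ for $R=2,4,8,\dots$. Sums over $R$ run over $R=1,2,4,\dots$. We measure solutions and sources by
\[
N_L(v)=\sup_{t\in\R}\|\partial v(t)\|_{L^2(r>L)}\quad(L\ge0),\qquad [F]_R=\sup_{|I|=R}\|F\|_{L^1(I;L^2(A_R))}.
\]
Let $\phi$ be given by (\ref{weight}) and (\ref{rho}). If $x\in A_R$ and $jR\le|t-t_0|\le(j+1)R$, then $\phi\lesssim(1+j+L/R)^{-3/2}$. Summing over $j\ge0$, we get
\begin{equation}\label{blocks}
\|\phi F\|_{L^1(\R;L^2(A_R))}\lesssim\min\{1,R/L\}^{1/2}\,[F]_R .
\end{equation}
From now on $\gamma=\delta/2\le\frac14$.

\begin{lemma}\label{facts}
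The following bounds hold uniformly in $h$.
\begin{enumerate}
\item[$(1)$] $N_L(U)\lesssim L^{-\gamma}$ for $L>0$.
\item[$(2)$] $[W_hv_h]_1\lesssim N_0(v_h)$, and $[W_hv_h]_R\lesssim R^{-\gamma}N_{R/4}(v_h)$ for $R\ge2$.
\item[$(3)$] $N_L(v_h)\lesssim h\langle L\rangle^{-\gamma/2}$ for $L\ge0$.
\end{enumerate}
\end{lemma}

{\bf Proof: } (1) Let $t_1\to-\infty$ and $t_2\to+\infty$ in Lemma \ref{ext}. For a precompact orbit the first two terms on the right tend to $0$, because $\rho(t_j)\to\infty$. By (\ref{poterr}) the third is $O(L^{-\delta})$.

(2) By Remark \ref{global}, $W_h$ is bounded in $Y(I)$ for $|I|=1$. Lemma \ref{str} gives
\begin{equation}\label{unit}
\sup_{|I|=1}\|v_h\|_{X(I)}\lesssim N_0(v_h),
\end{equation}
which settles the case $R=1$.

For $R\ge2$ let $\mathcal C=\{r>R/2+|t-t_0|\}$. This set contains $(t_0-\frac R2,t_0+\frac R2)\times A_R$. On $\mathcal C$, the function $U$ agrees with the solution of $\Box w+f(w)=\one_{\mathcal C}VU$ with data $\chi(2r/R)\vec U(t_0)$. The data are $O(R^{-\gamma})$ in $\HH$ by (1) and (\ref{hardy}), and the source is $O(R^{-\delta})$ in $L^1L^2$. Comparing with the zero solution in Proposition \ref{forced}, we get $\|\one_{\mathcal C}U\|_{X(\R)}\lesssim R^{-\gamma}$. The same holds for $U(\cdot+h)$.

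Since $p-1\ge1$ and $\|\one_{\mathcal C}V\|_{Y(\R)}\lesssim R^{-\delta}$, it follows that $\|\one_{\mathcal C}W_h\|_{Y(\R)}\lesssim R^{-\gamma}$. On $\mathcal C$, the function $v_h$ agrees with the solution of $\Box v=\one_{\mathcal C}W_hv$ with data $\chi(2r/R)\vec v_h(t_0)$. Thus $\|\one_{\mathcal C}v_h\|_{X(\R)}\lesssim N_{R/4}(v_h)$ by Lemma \ref{str}, and (2) follows from H\"older's inequality.

(3) Apply Lemma \ref{ext} to $v_h$ with $\mu=0$, and let $t_1\to-\infty$, $t_2\to+\infty$ as before. By (\ref{blocks}),
\begin{equation}\label{base}
N_L(v_h)^2\lesssim N_0(v_h)\sum_R\min\{1,R/L\}^{1/2}\,[W_hv_h]_R .
\end{equation}
Letting $L\to0$ gives $N_0(v_h)\lesssim\sum_R[W_hv_h]_R$. By (2), the terms with $R>R_1$ can be absorbed on the left if $R_1$ is a large constant. Hence
\[
N_0(v_h)\lesssim\sup_{|I|=1}\|W_hv_h\|_{L^1(I;L^2)} .
\]

By Remark \ref{global}, the time translates of $U$ form a precompact subset of $X([0,1])$. Therefore $\eta_B:=\sup_{|I|=1}\|(|U|-B)_+\|_{X(I)}$ tends to $0$ as $B\to\infty$. Also $\|v_h(t)\|_{L^2}\le h\|U_t\|_{L^\infty L^2}$. From (\ref{lin}) and (\ref{unit}) we now get
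\[
N_0(v_h)\lesssim\eta_B^{p-1}N_0(v_h)+(1+B^{p-1})\,h .
\]
Taking $B$ large yields $N_0(v_h)\lesssim h$. Inserting this and (2) into (\ref{base}), we find $N_L(v_h)^2\lesssim h^2L^{-\gamma}$ for $L\ge1$.\done

The next lemma is the main step. It concerns the free wave operator only.

\begin{lemma}[Gain of decay]\label{gain}
Let $a>0$. Suppose that $\vec v\in C(\R;\HH)$ satisfies $(\ref{mean})$, and that with $F=\Box v$
\[
N_L(v)\le\langle L\rangle^{-a}\quad(L\ge0),\qquad [F]_R\le R^{-a-\gamma}\quad(R=1,2,4,\dots).
\]
Then $N_L(v)\le C\langle L\rangle^{-a-\gamma/4}$, where $C$ depends only on $a$, $\gamma$ and $d$.
\end{lemma}

{\bf Proof: Step 1: a weighted virial identity.} Expand $r^\alpha v=\sum_k\psi_k(t,r)Y_k(\omega)$ and $r^\alpha F=\sum_kF_k(t,r)Y_k(\omega)$ in a real orthonormal basis of spherical harmonics. If $Y_k$ has degree $j$, put $\lambda_k=j+\alpha-1\ge0$. By (\ref{psi}),
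\[
\big(\partial_t^2-\partial_r^2+\lambda_k(\lambda_k+1)r^{-2}\big)\psi_k=F_k .
\]
Set
\[
b=\max\{0,a-\tfrac1{16}\},\qquad c_k=\min\{b,\lambda_k\},\qquad \Lambda_k=\lambda_k(\lambda_k+1)-c_k(c_k+1)\ge0 .
\]
Dropping the index $k$, the function $z=r^c\psi$ solves
\[
z_{tt}-z_{rr}+\frac{2c}rz_r+\frac\Lambda{r^2}z=r^cF_k .
\]

Let $L\ge1$ be dyadic, let $\phi$ be given by (\ref{weight}) and (\ref{rho}), and put $\Phi=r^{2(b-c)}\phi$. Multiplying by $\Phi z_r$ we obtain
\begin{equation}\label{virk}
\begin{aligned}
&-\frac d{dt}\int\Phi z_tz_r\,dr+\int\Phi\,r^cF_kz_r\,dr\\
&\qquad=\int\Big[\frac{\Phi_r}2(z_t^2+z_r^2)-\Phi_tz_tz_r+\frac{2c}r\Phi z_r^2+\Lambda\Big(\frac\Phi r-\frac{\Phi_r}2\Big)\frac{z^2}{r^2}\Big]dr .
\end{aligned}
\end{equation}
To justify this, insert a factor $\theta(r/R)$ and argue by density as in Lemma \ref{virial}. The extra terms vanish as $R\to\infty$ because $b<a$.

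We always have $\Phi_r\ge r^{2(b-c)}\phi_r\ge2|\Phi_t|$. If $\Lambda>0$, then $c=b$ and $\Phi=\phi$, so that $\frac\Phi r-\frac{\Phi_r}2\ge\frac\phi{4r}$. Thus the integrand on the right of (\ref{virk}) is nonnegative. On the rectangle
\[
\Pi_L(t_0)=\{(t,r):|t-t_0|\le L,\ L/4\le r\le L\}
\]
it is bounded below by a constant multiple of $L^{2b-1}q_k$, where
\[
q_k=(\partial_t\psi_k)^2+\Big(\partial_r\psi_k+\frac{c_k}r\psi_k\Big)^2+\frac{\Lambda_k}{r^2}\psi_k^2 .
\]

Now sum (\ref{virk}) over $k$ and integrate over $t\in\R$. Since $c_k\le b$, the hypothesis and (\ref{hardy}) give
\[
\sum_k\Big|\int\Phi z_tz_r\,dr\Big|\lesssim\sum_R\min\{1,R/\rho(t)\}^{3/2}R^{2b-2a}\to0\qquad\text{as }|t|\to\infty .
\]
By (\ref{blocks}), the source terms contribute at most a constant times
\[
\sum_R\min\{1,R/L\}^{1/2}R^{2b-2a-\gamma}\lesssim L^{2b-2a-\gamma},
\]
where we used $0<2(a-b)+\gamma<\frac12$. We conclude that, uniformly in $t_0$,
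\begin{equation}\label{q}
\frac1L\iint_{\Pi_L(t_0)}\sum_kq_k\,dr\,dt\lesssim L^{-2a-\gamma}.
\end{equation}

{\bf Step 2: the low harmonics.} We claim that
\begin{equation}\label{full}
\frac1L\iint_{\Pi_L(t_0)}\sum_k\Big[(\partial_t\psi_k)^2+(\partial_r\psi_k)^2+\frac{(1+\lambda_k)^2}{r^2}\psi_k^2\Big]dr\,dt\lesssim L^{-2a-\gamma/2}.
\end{equation}
If $\lambda_k>b$, then $\Lambda_k\gtrsim(1+\lambda_k)^2$, so these terms are controlled by (\ref{q}). For each of the finitely many remaining $k$ we have $c_k=\lambda_k=:\lambda$, and only the term $\psi_k^2/r^2$ needs to be estimated. For $z=r^\lambda\psi_k$, (\ref{q}) reads
\[
\iint_{\Pi_L(t_0)}(z_t^2+z_r^2)\,dr\,dt\lesssim L^{2\sigma},\qquad\sigma=\lambda+\frac12-a-\frac\gamma2 .
\]
Let $m_L(t_0)$ be the mean of $z$ over $\Pi_L(t_0)$. By the Poincar\'e inequality in the plane,
\begin{equation}\label{poin}
L^{-2}\iint_{\Pi_L(t_0)}|z-m_L(t_0)|^2\,dr\,dt\lesssim L^{2\sigma}.
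\end{equation}
Comparing overlapping rectangles, we deduce
\begin{equation}\label{chain}
|m_{2L}(t_0)-m_L(t_0)|+|m_L(t_1)-m_L(t_0)|\lesssim L^\sigma\qquad\text{for }|t_1-t_0|\le L .
\end{equation}

If $\sigma\ge0$, we sum (\ref{chain}) starting from $|m_1(t_0)|\lesssim1$, and get $|m_L(t_0)|\lesssim L^{\sigma+\gamma/4}$.

If $\sigma<0$, then (\ref{chain}) shows that $m_L(t_0)$ converges as $L\to\infty$ to a number $m_\infty$ independent of $t_0$, and that
\[
\sup_{t_0}|m_L(t_0)-m_\infty|\lesssim L^\sigma .
\]
Average this over $t_0\in[0,T]$ and let $T\to\infty$. By (\ref{mean}), the average of $m_L(t_0)$ tends to $0$. So $|m_\infty|\lesssim L^\sigma$ for all $L$, that is, $m_\infty=0$.

In both cases $|m_L(t_0)|\lesssim L^{\sigma+\gamma/4}$. With (\ref{poin}) this gives
\[
\frac1L\iint_{\Pi_L(t_0)}\frac{\psi_k^2}{r^2}\,dr\,dt\lesssim L^{-1-2\lambda}L^{2\sigma+\gamma/2}=L^{-2a-\gamma/2},
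\]
and (\ref{full}) is proved.

{\bf Step 3: removing the time average.} Let $L\ge8$ be dyadic and $I=[t_0-L,t_0+L]$. By (\ref{full}) for $L$ and $4L$,
\[
\frac1L\int_I\int_{L/4<r<4L}\Big(|\partial v|^2+\frac{v^2}{r^2}\Big)dx\,dt\lesssim L^{-2a-\gamma/2}.
\]
Put $y=\zeta(r/L)v$. Then $\|\vec y(t)\|_\HH\lesssim L^{-a-\gamma/4}$ for some $t\in I$. The function $\Box y$ is supported in $L/4\le r\le3L$, where $|\Box y|\lesssim|F|+L^{-1}|\nabla v|+L^{-2}|v|$. Hence $\|\Box y\|_{L^1(I;L^2)}\lesssim L^{-a-\gamma/4}$.

The energy inequality now gives $\|\partial v(t_0)\|_{L^2(A_L)}\lesssim L^{-a-\gamma/4}$ for all $t_0$. Summing over dyadic annuli finishes the proof, since bounded radii are covered by the hypothesis.\done

The last ingredient is a Carleman inequality whose weight does not depend on time.

\begin{lemma}[Carleman inequality]\label{carl}
Let $m\ge1$ and $m-\alpha\in\mathbb Z$. For real $y\in C_c^\infty(\R\times(\R^d\setminus\{0\}))$,
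\begin{equation}\label{car}
m\|r^{m-1}y\|_{L^2_{t,x}}+\|\nabla(r^my)\|_{L^2_{t,x}}\le7\|r^{m+1}\Box y\|_{L^2_{t,x}} .
\end{equation}
\end{lemma}

{\bf Proof: } Put $r=e^s$. Let $g(t,s)$ be the coefficient of $r^{m+\frac{d-2}2}y$ along a spherical harmonic of degree $j$, and let $\nu=j+\frac{d-2}2$. The corresponding coefficient of $-r^{m+\frac{d+2}2}\Box y$ is
\[
Pg=Sg-2mg_s,\qquad Sg=g_{ss}+(m^2-\nu^2)g-e^{2s}g_{tt}.
\]
Use the norm of $L^2(dt\,ds)$. The squares of the three norms in (\ref{car}) are the sums over all harmonics of $\|g\|^2$, of $\|g_s\|^2+\nu^2\|g\|^2$ and of $\|Pg\|^2$, respectively.

Integration by parts gives $\langle Sg,g_s\rangle=-\|e^sg_t\|^2$, and therefore
\begin{equation}\label{c1}
\|Pg\|^2=\|Sg\|^2+4m^2\|g_s\|^2+4m\|e^sg_t\|^2 .
\end{equation}
We also have
\begin{equation}\label{c2}
\langle Sg,g\rangle=-\|g_s\|^2+(m^2-\nu^2)\|g\|^2+\|e^sg_t\|^2 .
\end{equation}
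The choice of $m$ ensures $|m-\nu|\ge\frac12$, so $|m^2-\nu^2|\ge\frac m2$. From (\ref{c1}) and (\ref{c2}),
\[
\frac m2\|g\|^2\le\|Pg\|\,\|g\|+\frac1{4m}\|Pg\|^2,
\]
which implies $m\|g\|\le3\|Pg\|$. Returning to (\ref{c2}), we find
\[
\|g_s\|^2+\nu^2\|g\|^2\le\big(9+\tfrac14+3\big)\|Pg\|^2\le16\|Pg\|^2 .
\]
Summation over the harmonics gives (\ref{car}).\done

{\bf Proof of Theorem \ref{rigid}: } Start from Lemma \ref{facts}(3), and apply Lemma \ref{facts}(2) and Lemma \ref{gain} alternately to constant multiples of $v_h/h$. Each step raises the exponent by $\gamma/4$. Hence
\begin{equation}\label{rapid}
N_L(v_h)\le C_a\,h\,\langle L\rangle^{-a}\qquad\text{for every }a>0 .
\end{equation}

We next estimate $W_h$. By the equation, $U_{tt}\in C(\R;\dot H^{-1})$. By (\ref{rapid}), $\|r\,\partial_tv_h(t)\|_{L^2}\lesssim h$. Dividing by $h$ and letting $h\to0$, we get $\|rU_{tt}(t)\|_{L^2}\lesssim1$. So at each fixed time
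\[
-\Delta U+f(U)=g,\qquad g=VU-U_{tt},\qquad\|rg\|_{L^2}\lesssim1 .
\]
Let $H=(-\Delta)^{-1}|g|$. It is nonnegative, and it belongs to $\dot H^1$ by Hardy's inequality. Testing $-\Delta(\pm U-H)+f(\pm U)\le0$ against $(\pm U-H)_+$ shows that $|U|\le H$.

The Stein--Weiss inequality \cite{SW} gives
\[
\big\|r^{\frac{d-2}2-\frac dq}(-\Delta)^{-1}|g|\big\|_{L^q}\lesssim\|rg\|_{L^2}\qquad\text{if }2\le q<\infty\text{ and }\frac dq\ge\frac{d-4}2 .
\]
Because $d\le5$, we may take $q=d(p-1)+1$. Then $Z=r^{\frac{d-2}2}|U|$ satisfies $\int Z^qr^{-d}dx\lesssim1$. Since $|U|^{p-1}=r^{-2}Z^{p-1}$, for $B\ge1$ we have
\[
\big\|r|U|^{p-1}\one_{\{Z>B\}}\big\|_{L^d}^d=\int_{Z>B}Z^{q-1}r^{-d}dx\lesssim B^{-1}.
\]
By (\ref{pot}) and (\ref{lin}), it follows that
\[
|W_h|\le C_Br^{-2}+W^\sharp,\qquad\sup_t\|rW^\sharp(t)\|_{L^d}\lesssim B^{-1/d}.
\]
The H\"older and Sobolev inequalities now give
\begin{equation}\label{absorb}
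\|r^{m+1}W_hy\|_{L^2_{t,x}}\le C_B\|r^{m-1}y\|_{L^2_{t,x}}+C_0B^{-1/d}\|\nabla(r^my)\|_{L^2_{t,x}},
\end{equation}
with constants independent of $m$. Fix $B$ with $14C_0B^{-1/d}\le1$, and then fix an admissible $m\ge14C_B$.

Let $y=\theta(t/T)v_h$ with $T\ge1$. By (\ref{rapid}), (\ref{hardy}) and (\ref{absorb}), all the norms in (\ref{car}) are finite. The inequality (\ref{car}) holds for this $y$. To see this, multiply $y$ by $\chi(r/\epsilon)\theta(\epsilon r)$ and mollify. As $\epsilon\to0$, the commutator terms near the origin are $O(\epsilon^m)$ and those near infinity vanish by (\ref{rapid}).

Now
\[
\Box y=W_hy+2T^{-1}\theta'(t/T)\,\partial_tv_h+T^{-2}\theta''(t/T)\,v_h .
\]
After multiplication by $r^{m+1}$, the last two terms are $O(T^{-1/2})$ in $L^2_{t,x}$, by (\ref{rapid}) and (\ref{hardy}). The first term is absorbed in the left side of (\ref{car}) by (\ref{absorb}). Thus
\[
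\|r^{m-1}v_h\|_{L^2([-T,T]\times\R^d)}\lesssim T^{-1/2}.
\]
Letting $T\to\infty$ gives $v_h=0$. As $h\in(0,1]$ was arbitrary, $U$ is stationary.\done

{\bf Proof of Theorem \ref{main}: } By Proposition \ref{compact}, the forward orbit of $\vec u-\vec u_+$ is precompact. Each of its limit points is the initial value of a solution $U$ with precompact orbit and $E(U)=E(u)-E_+$. By Theorem \ref{rigid}, every such point lies in $\Sigma\times\{0\}$. A continuous curve with precompact range converges to its set of limit points, and that set is compact and connected. Time reversal gives the statement as $t\to-\infty$.\done

{\bf Proof of Corollary \ref{cor}: } A nonempty connected metric space which is at most countable is a single point, and this gives (1). If $-\Delta-V\ge0$ and $\varphi\in\Sigma$, testing the equation against $\varphi$ gives $\int|\varphi|^{p+1}dx\le0$. So $\Sigma=\{0\}$, and (2) follows from (1).\done

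\end{document}
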